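\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbf C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\OB}{\mathcal O\mathbb B}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Brieskorn lattices on rigid analytic varieties]
{Freeness of Brieskorn lattices\\ on rigid analytic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

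\begin{abstract}
We prove Hodge to De Rham degeneration for a function with proper critical set
on a smooth rigid analytic variety over a $p$-adic field, with coefficients in
any de Rham local system. No K\"ahler, projectivity or boundary hypothesis is
needed. The proof identifies the asymptotic Hodge filtration of the Brieskorn
lattice with Fontaine's filtration for a Galois representation. This also solves
the Birkhoff problem for the lattice.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a complete discretely valued field of characteristic $0$ with perfect
residue field of characteristic $p>0$. Our aim is the following result.

\medskip
\noindent
{\bf Main Theorem.}
{\it Let $f$ be an analytic function on a smooth separated rigid analytic variety
$Z$ over $K$, whose critical set $C_f$ is proper over $K$. Let $\mathbb E$ be a de
Rham $\Z_p$-local system on $Z$, with associated filtered connection
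$(\cE,\nabla,F)$. Put
\begin{equation}\label{lattice}
\cL_f:=\bigoplus_{r\in\Z}u^{-r}F^r(\cE\otimes\Omega_Z^\bullet),\qquad
\delta:=\nabla+u^{-1}df\wedge,\qquad
\vartheta:=u\partial_u-u^{-1}f,
\end{equation}
and let $\cH^k:=\varprojlim_m\HH^k(Z,(\cL_f/u^m\cL_f,\delta))$ be the $k$-th
Brieskorn lattice.

\smallskip
{\rm 1.} $\cH^k$ is a free $K[[u]]$-module of finite rank, and
$\cH^k/u^m\cH^k=\HH^k(Z,\cL_f/u^m\cL_f)$ for all $m$. Thus the $u$-adic spectral
sequence of $\cL_f$ degenerates at $E_1$.

\smallskip
\noindent
Suppose moreover that $f$ vanishes on $C_f$.

\smallskip
{\rm 2.} We have $\cH^k[u^{-1}]=\bigoplus_\alpha G^{k,\alpha}((u))$, a finite sum
over $\alpha\in\Q\cap[0,1)$, where $G^{k,\alpha}$ is a finite dimensional space on
which $N:=\alpha-\vartheta$ is a nilpotent operator. There are a de Rham
representation $T^k$ of $\mathrm{Gal}(\bar K/K)$ and a filtered isomorphism
\[
D_{\dR}(T^k)\ \simeq\ \bigoplus_\alpha\,(G^{k,\alpha},F),
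\]
where $F$ is the asymptotic Hodge filtration. The operator $N$ comes from a
morphism of representations $T^k(1)\to T^k$.

\smallskip
{\rm 3.} $\cH^k$ has a basis on which $\vartheta$ acts by $u^{-1}A_0+A_1$, with
$A_0$ and $A_1$ constant. The matrix $A_1$ is diagonal, and has the entry
$\alpha-r$ with multiplicity $\dim\gr_F^rG^{k,\alpha}$.}

\medskip
Here $F^r(\cE\otimes\Omega^k):=F^{r-k}\cE\otimes\Omega^k$. For $\mathbb E=\Z_p$
the complex $\cL_f$ is isomorphic to the usual one,
$(\Omega_Z^\bullet[u],\,ud+df\wedge)$. The Gauss--Manin operator $\vartheta$
commutes with $\delta$, and $u\vartheta$ preserves each $u^m\cL_f$, so that
$\vartheta$ acts on $\cH^k[u^{-1}]$. Give $u^jG^{k,\alpha}$ the order $\alpha+j$,
and let $V^\gamma$ consist of the series with all terms of order $\ge\gamma$.
Following Varchenko \cite{Va} and Scherk--Steenbrink \cite{ScSt}, the asymptotic
Hodge filtration is $F^rG^{k,\alpha}:=\gr_V^\alpha(u^r\cH^k)$.

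The theorem implies a statement about direct images.

\medskip
\noindent
{\bf Corollary.}
{\it Let $Z$ and $\mathbb E$ be as above, $S$ a rigid analytic space over $K$,
$\mathcal Z\subset Z\times S$ an open subspace and $q:\mathcal Z\to S$ the
projection. Let $\Phi$ be a function on $\mathcal Z$ whose relative critical set
is proper over $S$, and define $\cL_\Phi$ by \eqref{lattice} with
$\Omega^\bullet_{\mathcal Z/S}$. Then each $R^kq_*(\cL_\Phi/u^m\cL_\Phi)$ is a
locally free $\cO_S[u]/u^m$-module of finite rank.}

\medskip
K.~Saito \cite{KS} proved the coherence of the direct images of the relative De
Rham complex for a flat holomorphic map with proper critical set, under boundary
conditions. His motivation was the theory of primitive forms for a compact,
possibly non-isolated, critical set \cite{LLS}. Beyond finiteness, that theory
needs the Brieskorn lattice to be free and to have a basis as in 3. For an isolated
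critical point these are theorems of Sebastiani \cite{Se} and M.~Saito \cite{MS}.

For a critical set of positive dimension, freeness is a form of Hodge theory. For
a projective function on a complex algebraic variety it is the theorem of
Barannikov and Kontsevich. Sabbah \cite{Sab} proved it with Hodge module
coefficients, and Ogus--Vologodsky \cite{OV} treated algebraic functions with
proper critical set. Mochizuki \cite{Mo} extended it to holomorphic functions with
compact critical set on K\"ahler manifolds. Over $\mathbb C$ some such hypothesis
is necessary, as $f=0$ on the Iwasawa manifold shows.

Over $K$, Scholze \cite{Sch} proved degeneration for all smooth proper rigid
varieties and all de Rham local systems. This is the case $f=0$ of the Main
Theorem. Diao--Lan--Liu--Zhu \cite{DLLZ2} and Lan--Liu--Zhu \cite{LLZ} extended
his comparison theorem to proper varieties with a normal crossing divisor, and
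\cite{DLLZ2} compares nearby cycles along a smooth divisor. For vanishing cycles
and intersection cohomology of rigid spaces see also \cite{Zh,Ya}. In our setting
neither $Z$ nor a fiber of $f$ is proper, and no compactification is given. The
main work is to move the problem to a proper divisor. For non-constant
$\mathbb E$ the result seems to be new even for algebraic $Z$ and $f$, since
$\cE$ does not come with a complex variation of Hodge structure.

\medskip
We argue in four steps.

\medskip
\noindent
{\bf Step 1.} We resolve the graph of $f$ over $C_f$. This replaces $\cL_f$ by a
logarithmic complex $\cL$ on a space $Y$ containing a proper divisor $P$.

\smallskip
\noindent
{\bf Step 2.} The order of vanishing along $P$ defines a filtration $V$ of
$\cL[u^{-1}]$. Its graded pieces are filtered logarithmic De Rham complexes
supported on $P$.

\smallskip
\noindent
{\bf Step 3.} We compare these pieces with Kummer \'etale cohomology of the strata
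of $P$. It follows that their Hodge filtrations are strict.

\smallskip
\noindent
{\bf Step 4.} The eigenvalues of $\vartheta$ separate the graded pieces. This
carries strictness back to the lattice.

\begin{remark}
(i) A filtration by the order in $u$ is also the tool of \cite{SaSa}; compare
\cite{Mo}. The kernel of $dg\wedge$ used in Lemma \ref{graded} is an analogue of
Kontsevich's complex \cite{ESY}. The construction of $T^k$ is modelled on
Beilinson's construction of nearby cycles \cite{Be}. The deduction of 3 from 2 is
M.~Saito's argument \cite{MS}, with de Rham representations in place of mixed
Hodge structures.

(ii) We construct $T^k$ from a resolution, and we neither prove nor use that it is
independent of this choice. We do not treat the higher residue pairing, so no
compatibility with it is asserted in 3.
\end{remark}

\noindent
{\it Notation.} Rigid varieties are regarded as adic spaces, and ``snc'' means
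simple normal crossing. We write $\CC$ for the completion of $\bar K$. We fix a
generator $\epsilon$ of $\Z_p(1)$ and the corresponding element $t\in B_{\dR}^+$.
All filtrations are decreasing.

\section{Step 1: A logarithmic model of the twisted De Rham complex}

The complex $\cL_f/u\cL_f=\gr_F\cE\otimes\Omega_Z^\bullet$ has the $\cO_Z$-linear
differential $\gr\nabla+df\wedge$. As $\gr\nabla$ lowers the degree in
$\gr_F\cE$, this complex has a finite filtration with quotients
\begin{equation}\label{koszul}
\gr_F^a\cE\otimes(\Omega_Z^\bullet,\,df\wedge)\qquad(a\in\Z).
\end{equation}
We call the passage to these quotients, here and for similar complexes below, the
{\it Koszul reduction}. It shows that the cohomology sheaves of $\cL_f/u\cL_f$ are
coherent and supported in $C_f$. Hence $\HH^k(Z,\cL_f/u^m\cL_f)$ has finite
dimension \cite{Ki} and depends only on a neighborhood of $C_f$.

Since $C_f$ is proper, $f$ takes finitely many values on it. To prove 1, we may
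make a finite extension of $K$, separate these values, and subtract constants from
$f$. A Tate twist of $\mathbb E$ only multiplies $\cL_f$ by a power of $u$. So in
proving the Main Theorem we assume that
\[
Z\text{ is quasi-compact},\qquad f|_{C_f}=0,\qquad F^0\cE=\cE .
\]

Let $W$ be the product of $Z$ with the closed unit disc, with coordinate $w$. Put
\[
h:=f+w,\qquad \Gamma:=\{w=0\},\qquad \Gamma':=\{h=0\},\qquad C:=C_f\times\{0\}.
\]
The divisors $\Gamma$ and $\Gamma'$ are smooth, they contain $C$, and they are
transversal outside $C$. Apply \cite[Theorems 1.1.6 and 1.1.13]{Te} to the blow-up
of $C$, with the inverse images of $\Gamma$ and $\Gamma'$ as boundary. This gives:

\medskip
\noindent
{\bf Fact 1.} {\it There is a composition $\pi:Y\to W$ of blow-ups with centers
over $C$, such that $Y$ is smooth, $\pi^{-1}(C)$ is a divisor, and
$D:=\pi^{-1}(\Gamma\cup\Gamma')_{\rm red}$ is snc.}

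\medskip
Put $g:=h\circ\pi$ and $E:=\pi^{-1}(\Gamma)_{\rm red}$. Then
\begin{equation}\label{divisors}
D=E+D_0,\qquad \operatorname{div}(g)=D_0+P,\qquad P=\sum_{i\in I}m_iD_i\quad(m_i>0).
\end{equation}
Here $D_0$ is the strict transform of $\Gamma'$, which is smooth, and the $D_i$
$(i\in I)$ are the components of $\pi^{-1}(C)$. Each $D_i$ with $i\in I$ is proper
over $K$. We keep the names $\mathbb E$ and $\cE$ for their pull-backs.

\begin{lem}\label{dg}
The form $dg$ is a nowhere vanishing section of $\Omega^1_Y(\log E)(-P)$.
\end{lem}

\begin{proof}
Outside $P$ the map $\pi$ is an isomorphism. The section $dh=df+w\cdot dw/w$ of
$\Omega^1_W(\log\Gamma)$ vanishes only where $w=0$ and $df=0$, that is, on $C$.

Near a point $y$ of $P$, write $g=x_0x^m$. Here $x^m=\prod x_i^{m_i}$ is an
equation of $P$, and $x_0$ is a unit or an equation of $D_0$. Then
$x^{-m}dg=dx_0+x_0\sum m_i\,dx_i/x_i$. If $x_0(y)\ne0$, this has a non-zero
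residue at $y$. If $x_0(y)=0$, its value at $y$ is $dx_0$, which is part of a basis
of $\Omega^1_Y(\log E)$.
\end{proof}

\begin{lem}\label{loginv}
The pull-back $\Omega^k_W(\log\Gamma)\to R\pi_*\Omega^k_Y(\log E)$ is an
isomorphism for every $k$.
\end{lem}

\begin{proof}
For algebraic varieties this is a standard result \cite[Theorem 31.1]{MP}. Call a
blow-up of a smooth variety with snc boundary {\it admissible} if its center is
smooth, lies in the boundary, and has normal crossings with it. Locally, such a
blow-up is an \'etale pull-back of the blow-up of a coordinate subspace in an
affine space. By GAGA and flat base change, the assertion holds for compositions of
admissible blow-ups.

The direct images are coherent, so we may work near a classical point of $W$. The
local rings of affinoid algebras are excellent, so Hironaka's principalization
\cite[Main Theorem II]{Hi} applies over them. Near the point we obtain
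$Y''\to Y'\to Y\to W$, where both $Y'\to W$ and $Y''\to Y$ are compositions of
admissible blow-ups. The direct images to $W$ of the logarithmic $k$-forms give
maps $A_W\to A_Y\to A_{Y'}\to A_{Y''}$. Both composites of two consecutive maps are
isomorphisms. Hence all three maps are isomorphisms.
\end{proof}

On $Y$ we put
\[
\cD:=\cE\otimes\Omega_Y^\bullet(\log E),\qquad
\cG:=\bigoplus_{j\in\Z}u^j\cD\ \supset\ \cL:=\bigoplus_{j\in\Z}u^jF^{-j}\cD,
\]
with $\delta:=\nabla+u^{-1}dg\wedge$ and $\vartheta:=u\partial_u-u^{-1}g$. Fix $n$
such that $F^{n+1}\cD=0$.

\begin{lem}\label{model}
There are isomorphisms
$\HH^{k+1}(Y,\cL/u^m\cL)\simeq\HH^k(Z,u^{-1}\cL_f/u^{m-1}\cL_f)$,
compatible with $m$, $u$ and $u\vartheta$.
\end{lem}

\begin{proof}
By Lemma \ref{loginv} and the projection formula, we may replace $(Y,E,g)$ by
$(W,\Gamma,h)$. The residue $\omega\wedge dw/w\mapsto\omega|_\Gamma$ commutes with
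$\delta$ and $\vartheta$, and maps $F^r$ onto $F^{r-1}$. So it maps the lattice on
$W$ onto $u^{-1}\cL_f$, lowering the degree by one. Its kernel is the complex
$\cL_h$ without poles. As $h$ has no critical point, $\cL_h/u^m\cL_h$ is acyclic by
\eqref{koszul}.
\end{proof}

\section{Step 2: The $V$-filtration and its graded pieces}

Let $M$ be a common multiple of the $m_i$. The indices $\alpha,\beta,\gamma$ will
run over $\frac1M\Z$, always with $0\le\alpha<1$. Put
$\cI^\gamma:=\cO_Y(-\lceil\gamma P\rceil)$ for $\gamma\ge0$, and
$\cI^\gamma:=\cO_Y$ for $\gamma\le0$.

\medskip
\noindent
{\bf Definition 1.} We set $V^\gamma\cG:=\bigoplus_ju^j\,\cI^{\gamma-j}\cD$ and
$\gr_V^\gamma:=V^\gamma/V^{\gamma+1/M}$. Subcomplexes of $\cG$ carry the induced
filtration.

\medskip
By Lemma \ref{dg}, $\delta$ preserves $V^\gamma\cG$, and so does $\vartheta$. We
have $uV^\gamma\cG=V^{\gamma+1}\cG$ and $V^{-n}\cL=\cL$.

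\begin{lem}\label{cofinal}
{\rm i)} For $\gamma\ge0$, the inclusion $V^\gamma\cL\subset V^\gamma\cG$ is a
quasi-isomorphism.

{\rm ii)} For $\gamma\ge m$, the projection
$\cL/u^m\cL\to\cL/(u^m\cL+V^\gamma\cL)$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
We have $V^\gamma\cL/V^\gamma(u\cL)=\bigoplus_r\cI^{\gamma+r}\gr_F^r\cD$. For
$\gamma\ge0$, the Koszul reduction of this complex consists of the complexes
\[
\gr_F^a\cE\otimes\cI^{\gamma+a}\otimes
\bigl(\textstyle\bigwedge^\bullet(\Omega^1_Y(\log E)(-P)),\ dg\wedge\bigr)
\qquad(a\ge0).
\]
They are acyclic by Lemma \ref{dg}. Multiplying by $u^r$, we see that
$V^\gamma(u^r\cL)/V^\gamma(u^{r+1}\cL)$ is acyclic whenever $r\le\gamma$. The cases
$r<0$ give i), and the cases $0\le r<m$ give ii).
\end{proof}

Let $P_\alpha$ be the sum of those $D_i$ $(i\in I)$ for which $\alpha m_i\in\Z$.
Put $F^r\gr_V^\alpha\cG:=\gr_V^\alpha(u^r\cL)$. Explicitly,
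\begin{equation}\label{grV}
\gr_V^\alpha\cG=\bigoplus_{j\ge0}u^{-j}(\cI^{\alpha+j}\cD)|_{P_\alpha},\qquad
F^r\gr_V^\alpha\cG=\bigoplus_{j\ge0}u^{-j}(\cI^{\alpha+j}F^{r+j}\cD)|_{P_\alpha}.
\end{equation}

\noindent
{\bf Definition 2.} Let $\eta:=dg/g$ and
$\cN_\alpha:=\bigl(\cE\otimes\Omega_Y^\bullet(\log D)\otimes\cI^\alpha(-D_0)\bigr)|_{P_\alpha}$.
For a variable $s$, we give $\cN_\alpha[s]$ the differential
$\nabla+(s-\alpha)\eta\wedge$ and the filtration
$F^r\cN_\alpha[s]:=\bigoplus_{j\ge0}s^jF^{r+j}\cN_\alpha$.

\medskip
The inclusion $\Omega_Y^k(\log D)(-D_0)\subset\Omega_Y^k(\log E)$ gives a map from
$\cN_\alpha$ to the summand $j=0$ of \eqref{grV}. We extend it to
\[
\nu:\cN_\alpha[s]\longrightarrow\gr_V^\alpha\cG,\qquad
s^j\omega\longmapsto(\alpha-\vartheta)^j\omega .
\]

\begin{lem}\label{graded}
The map $\nu$ is a filtered quasi-isomorphism. The inclusion
$F^0\cN_\alpha[s]\subset F^r\cN_\alpha[s]$ is a quasi-isomorphism for $r\le0$.
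\end{lem}

\begin{proof}
For $\omega\in\cN_\alpha$ we have
$(\alpha-\vartheta)(\eta\wedge\omega)=\alpha\,\eta\wedge\omega+u^{-1}dg\wedge\omega$.
Therefore $\nu(\nabla\omega+(s-\alpha)\eta\wedge\omega)=\delta\nu(\omega)$. As
$\vartheta$ commutes with $\delta$, the map $\nu$ is a chain map. It is filtered
because $\vartheta(u^r\cL)\subset u^{r-1}\cL$.

Both filtrations are exhaustive and vanish for $r>n$, so it is enough to examine
$\gr_F^r$. By the Koszul reduction we may take $\cE=\cO_Y$. The two complexes then
have the terms
\[
s^{k-r}\cN_\alpha^k\qquad\text{and}\qquad
u^{r-k}\bigl(\cI^{\alpha+k-r}\Omega^k_Y(\log E)\bigr)|_{P_\alpha}
\qquad(k\ge r),
\]
with the differentials $s\eta\wedge$ and $u^{-1}dg\wedge$. The form $\eta$ has
non-zero residues along $P$. Together with Lemma \ref{dg}, this shows that both
are truncations of locally split exact Koszul complexes. They are acyclic for
$r\le0$, which proves the second assertion.

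For $r>0$ their cohomology lies in degree $r$. It is obtained by tensoring the
following subbundles, defined near $P$, with $\cI^\alpha|_{P_\alpha}$:
\[
\ker\bigl(\eta\wedge\ \text{on}\ \Omega^r_Y(\log D)(-D_0)\bigr)\ \subset\
\ker\bigl(dg\wedge\ \text{on}\ \Omega^r_Y(\log E)\bigr).
\]
By Lemma \ref{dg}, the right side equals
$dg\wedge\Omega_Y^{r-1}(\log E)(P)=\eta\wedge\Omega_Y^{r-1}(\log E)(-D_0)$.
This is contained in the left side, so the two are equal.
\end{proof}

\begin{lem}\label{nilpotent}
For every $\gamma$, the space $\HH^k(Y,\gr_V^\gamma\cG)$ has finite dimension, and
$\vartheta-\gamma$ is nilpotent on it.
\end{lem}

\begin{proof}
Since $\vartheta u=u(\vartheta+1)$, we may take $\gamma=\alpha$. By Lemma
\ref{graded} the space is $\HH^k(Y,F^0\cN_\alpha[s])$. The terms of this complex are
coherent sheaves on the proper space $P_\alpha$, which gives finiteness.

We must show that $s$ is nilpotent. Order the components of $P_\alpha$ and filter
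$\cN_\alpha[s]$ by the ideals of their partial sums. Each quotient is a
logarithmic De Rham complex restricted to one component $D_i$. Contraction with the
canonical section $x_i\partial_{x_i}$ of $T_Y(-\log D)|_{D_i}$ is a homotopy
between zero and the residue along $D_i$. This residue is
$\lceil\alpha m_i\rceil+(s-\alpha)m_i=m_is$. So $s$ kills the hypercohomology of
each quotient.
\end{proof}

\section{Step 3: $p$-adic comparison on the proper divisor}

Put $\cN[s]:=\bigoplus_\alpha\cN_\alpha[s]$. The whole section is devoted to the
proof of one lemma.

\begin{lem}\label{comparison}
The maps $\HH^k(Y,F^r\cN[s])\to\HH^k(Y,\cN[s])$ are injective. The filtered space
$\HH^k(Y,\cN[s])$ is $D_{\dR}$ of a de Rham representation $T_Y^k$, and $s$ comes
from a morphism $T_Y^k(1)\to T_Y^k$.
\end{lem}

\noindent
{\bf A) Results from logarithmic $p$-adic Hodge theory.}

Let $X$ be a smooth rigid variety over $K$ with the log structure of an snc
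divisor. Let $X_J$ be the intersection of a set $J$ of its components, with
$X_\emptyset=X$. Write $X_J^\partial$ for $X_J$ with the log structure pulled back
from $X$. Cohomology of $X_{J,\CC}^\partial$ will mean pro-Kummer \'etale
cohomology.

The pro-Kummer \'etale site of $X_J^\partial$ carries functorial filtered period
sheaves $\mathbb B_{\dR}\subset\OB:=\OB_{\dR,\log}$, with
$\gr^r\mathbb B_{\dR}=\widehat\cO(r)$ \cite[\S2.2]{DLLZ2}. The sheaf $\OB$ is an
$\cO$-algebra with a logarithmic connection. For a section $x$ of the log structure
with a system $x^\flat$ of $p$-power roots, it contains the element
$\log(x/[x^\flat])\in F^1$, whose differential is $dx/x$.

\medskip
\noindent
{\bf Fact 2} (\cite[2.3.15, 2.3.17, 2.3.20, 2.4.2, 3.3.2]{DLLZ2},
\cite[\S2.5]{LLZ}, \cite[5.4.3]{DLLZ1}).
{\it

{\rm a)} The map $\mathbb B_{\dR}\to\OB\otimes\Omega^\bullet_X(\log)$ on
$X_J^\partial$ is a quasi-isomorphism on each $\gr^r$.

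{\rm b)} Suppose $X$ is affinoid with a toric chart $x_1,\dots,x_d$. Consider the
tower over $X^\partial_{J,\CC}$ obtained by extracting all roots of the $x_i$. Its
group is $\widehat\Z(1)^d$, with generators $\sigma_i$. On the tower, all positive
powers of $x_j$ $(j\in J)$ are zero in $\widehat\cO$ and in $\OB$, and
\[
\gr^0\OB=\widehat\cO[W_1,\dots,W_d],\qquad\sigma_iW_j=W_j-\delta_{ij}.
\]
This sheaf has no higher cohomology on the tower.

{\rm c)} For such $X$, the cohomology $H^*(X_\CC,\gr^0\OB)$ is
$\cO(X)\widehat\otimes_K\CC$, placed in degree $0$.}

\medskip
\noindent
{\bf Fact 3} (\cite[\S\S2.2--2.4]{LLZ}).
{\it Let $X$ be proper, and let $\mathbb L$ be a Kummer \'etale $\Z_p$-local system
on $X$. Then $H^k(X^\partial_{J,\CC},\mathbb L)$ is finitely generated, and
\[
H^k(X^\partial_{J,\CC},\mathbb L)\otimes_{\Z_p}\CC\ \simeq\
H^k(X^\partial_{J,\CC},\mathbb L\otimes\widehat\cO).
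\]}

This is the primitive comparison theorem for boundary strata. It is proved there
modulo $p$. The form above follows by the usual passage to the limit, as in the
proof of \cite[Theorem 8.4]{Sch}.

\medskip
\noindent
{\bf B) Local systems attached to $g$.}

Give $Y$ the log structure of $D$, and put $m_0:=1$. From now on, $J$ runs over the
subsets of $I\cup\{0\}$ {\it which meet $I$}. Each $Y_J:=\bigcap_{j\in J}D_j$ is
then proper. We use three Kummer \'etale local systems on $Y$.

\smallskip
1. The first is $\mathbb E$. By the definition of a de Rham local system
\cite[Definition 8.3]{Sch} and by pull-back, we have a filtered horizontal
isomorphism $\mathbb E\otimes\OB\simeq\cE\otimes\OB$.

\smallskip
2. Let $\mathbb F$ be the permutation local system on the $M$-th roots of $g$. The
algebra of functions on the corresponding normal covering of $Y$ is
\[
\cA=\bigoplus_\alpha\cA_\alpha,\qquad
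\cA_\alpha:=g^{-\alpha}\,\cO_Y\bigl(-\lceil\alpha(D_0+P)\rceil\bigr).
\]
Its sections are sections of $\mathbb F\otimes\cO$. So on $Y_J^\partial$ we have a
horizontal map $\cA|_{Y_J}\to\mathbb F\otimes\OB$. If $\alpha m_j\notin\Z$ for some
$j\in J$, then a generator of $\cA_\alpha$ contains a positive power of an equation
of $D_j$, and it maps to zero by Fact 2 b). The map therefore factors through the
quotient
\[
\cA_J:=\bigoplus_{\alpha\,:\ \alpha m_j\in\Z\ \text{for all}\ j\in J}\cA_\alpha|_{Y_J}.
\]

3. For $l\ge1$, let $\Lambda_l:=\Q_p[\epsilon]/\epsilon^l$ be the truncated
symmetric algebra of $\Q_p(1)$. Push out the $\Z_p(1)$-torsor of the systems
$g^\flat$ along $\exp:\Z_p(1)\to\Lambda_l^\times$. This gives a local system
$\mathbb U_l$ of free $\Lambda_l$-modules of rank one. The divided powers of
$\epsilon$ provide it with a $\Z_p$-lattice.

A choice of $g^\flat$ gives a generator $v$ of $\mathbb U_l$ and an element
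$\lambda:=\log(g/[g^\flat])$. Changing $g^\flat$ by $\epsilon$ changes them to
$\exp(\epsilon)v$ and $\lambda-t$. Put $s:=\epsilon\otimes t^{-1}$. Then
$e:=\exp(s\lambda)v$ is independent of the choice, and $\nabla e=s\eta\,e$. Since
$\exp(s\lambda)$ is a unit in $F^0$, we get a filtered horizontal isomorphism
\[
\mathbb U_l\otimes\OB\ \simeq\ (\cO_Y[s]/s^l,\ d+s\eta)\otimes\OB,
\]
where $s^j$ has filtration degree $-j$.

\smallskip
We put
\[
\mathbb L_l:=\mathbb E\otimes\mathbb F\otimes\mathbb U_l,\qquad
\cM_{J,l}:=\bigl(\cE\otimes\cA_J\otimes\Omega^\bullet_Y(\log D)[s]/s^l,\ \nabla+s\eta\wedge\bigr).
\]
The three constructions give filtered maps, compatible with restriction in $J$,
with change of $l$ and with the Galois action:
\begin{equation}\label{zigzag}
\begin{split}
R\Gamma(Y^\partial_{J,\CC},\mathbb L_l)\otimes_{\Q_p}B_{\dR}
\ &\longrightarrow\
R\Gamma\bigl(Y^\partial_{J,\CC},\mathbb L_l\otimes\OB\otimes\Omega^\bullet_Y(\log D)\bigr)\\
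&\longleftarrow\ R\Gamma(Y_J,\cM_{J,l})\otimes_KB_{\dR}.
\end{split}
\end{equation}

\medskip
\noindent
{\bf C) Comparison on one stratum.}

\begin{lem}\label{stratum}
Both maps in \eqref{zigzag} are quasi-isomorphisms on each $\gr^r$.
\end{lem}

\begin{proof}
{\it The first map.} By Fact 2 a), we need the conclusion of Fact 3 for
$\mathbb L_l$ on $Y_J^\partial$. Although $Y$ is not proper, $Y_J^\partial$ is a
stratum of a proper variety, as follows.

Let $X$ be the fiber product over $Y_J$ of the projective completions of the line
bundles $\cO(D_j)|_{Y_J}$, $j\in J$. Its boundary consists of the zero sections, the
sections at infinity, and the inverse images of the divisors cut on $Y_J$ by the
other components of $D$. Embed $Y_J$ as the intersection of the zero sections. The
log structure of an snc divisor is determined by the line bundles of its components
together with their canonical sections. These data on $X$ and on $Y$ have the same
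restriction to $Y_J$. So $X$ induces the log structure of $Y_J^\partial$.

The leading term of $g$ along $Y_J$ is a meromorphic function $\bar g$ on $X$. It is
a monomial on the fibers and is invertible outside the boundary. It restricts to
the same section of the log structure of $Y_J^\partial$ as $g$ does. Hence
$\mathbb F$ and $\mathbb U_l$ on $Y_J^\partial$ are restrictions of the local systems
attached to $\bar g$. The \'etale local system $\mathbb E|_{Y_J}$ extends to $X$ by
pull-back. Now Fact 3 applies.

\smallskip
{\it The second map.} Let $\mu$ be the projection from the pro-Kummer \'etale site of
$Y^\partial_{J,\CC}$ to the analytic site of $Y_J$. We claim that
\begin{equation}\label{local}
\cA_J\widehat\otimes_K\CC\ \xrightarrow{\ \sim\ }\ R\mu_*(\mathbb F\otimes\gr^0\OB).
\end{equation}
This suffices. Indeed, the isomorphisms 1 and 3 of {\bf B)} and the projection
formula account for the other tensor factors. Moreover, coherent cohomology of the
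proper space $Y_J$ commutes with $\widehat\otimes_K\CC$.

To prove \eqref{local}, take a toric chart in which $g$ is a unit times a monomial
$\prod x_i^{b_i}$, with $b_j=m_j$ for $j\in J$. By finite \'etale descent we may
assume that the unit is an $M$-th power. Then $\mathbb F\otimes\CC$ is a sum of
characters $\chi_\alpha$ of the group of the tower. We index them so that
$\prod x_i^{-\alpha b_i}$ becomes invariant after twisting by $\chi_\alpha$. In
particular, $\chi_\alpha(\sigma_i)=1$ exactly when $\alpha b_i\in\Z$. By Fact 2 b),
we must compute the continuous cohomology of $\widehat\Z(1)^d$ with values in
\[
\chi_\alpha\otimes R\,[W_j:j\in J].
\]
Here $R$ is the value of $\gr^0\OB$ on the tower of the smooth variety $Y_J$, taken
with its own log structure given by the $x_i$, $i\notin J$. The $\sigma_j$ with
$j\in J$ act trivially on $R$.

Let $j\in J$. If $\chi_\alpha(\sigma_j)\ne1$, then $\sigma_j-1$ is a non-zero scalar
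plus an operator lowering the degree in $W_j$. It is bijective, and all cohomology
vanishes. If $\chi_\alpha(\sigma_j)=1$, then $\sigma_j-1$ is surjective, and its
kernel consists of the polynomials independent of $W_j$.

Thus only the $\alpha$ occurring in $\cA_J$ contribute. For them we are left with
the cohomology of the $\sigma_i$, $i\notin J$, on $\chi_\alpha\otimes R$. Apply
Fact 2 c) to the smooth covering of $Y_J$ given by the $x_i^{1/M}$, $i\notin J$, and
take invariants under its finite Galois group. The result lies in degree $0$. It is
the free $\cO_{Y_J}\widehat\otimes\CC$-module generated by
$\prod_{i\notin J}x_i^{\lceil\alpha b_i\rceil-\alpha b_i}$, which is
$\cA_\alpha|_{Y_J}\widehat\otimes\CC$. This proves \eqref{local}.
\end{proof}

\medskip
\noindent
{\bf D) Gluing of the strata.}

Alternating sums of restriction maps give a complex
\begin{equation}\label{MV}
0\to\cN[s]/s^l\to\bigoplus_{\#J=1}\cM_{J,l}\to\bigoplus_{\#J=2}\cM_{J,l}\to\cdots .
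\end{equation}
It is exact on each $F^r$. To see this, remove the common locally free factor
$\cE\otimes\Omega^k_Y(\log D)[s]/s^l$ and fix $\alpha$. If $\alpha\ne0$, no $J$
containing $0$ contributes, and we have the Mayer--Vietoris resolution of the line
bundle $\cA_\alpha|_{P_\alpha}=g^{-\alpha}\cI^\alpha(-D_0)|_{P_\alpha}$. If
$\alpha=0$, the terms with $0\notin J$ resolve $\cO_{P_0}$, and those with $0\in J$
resolve $\cO_{P_0\cap D_0}$. Together they resolve the kernel $\cO(-D_0)|_{P_0}$ of
the restriction between these two sheaves.

Form the total complexes of \eqref{zigzag} over all $J$, with $J$ placed in degree
$\#J-1$. Let $T_l^k$ be the cohomology of the total complex of the
$R\Gamma(Y^\partial_{J,\CC},\mathbb L_l)$. It is a finite dimensional $p$-adic Galois
representation. Put $\cK:=R\Gamma(Y,\cN[s]/s^l)$. By Lemma \ref{stratum} and
\eqref{MV}, we have compatible equivariant isomorphisms
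\begin{equation}\label{truncated}
T_l^k\otimes B_{\dR}^+/t^b\ \simeq\ H^k\bigl((F^0/F^b)(\cK\otimes_KB_{\dR})\bigr)
\qquad(b\ge1).
\end{equation}

The filtration of $\cK$ is finite, and its graded pieces have finite dimensional
cohomology. So, up to filtered quasi-isomorphism, $\cK$ is a finite sum of complexes
of two kinds. The first kind is a single line. The second is an isomorphism between
two lines which raises the filtration degree by some $c\ge1$. A summand of the
second kind contributes
\[
B_{\dR}^+/t^b\xrightarrow{\ t^c\ }B_{\dR}^+/t^b
\]
to the right side of \eqref{truncated}. For $b>c$ its cohomology is not free over
$B^+_{\dR}/t^b$, whereas the left side is free. Hence there is no such summand, and
$H^k(F^r\cK)\to H^k(\cK)$ is injective. The limit of \eqref{truncated} now reads
$T_l^k\otimes B_{\dR}^+\simeq F^0(H^k(\cK)\otimes B_{\dR})$. Therefore $T_l^k$ is de
Rham, and as filtered spaces
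\begin{equation}\label{DdR}
D_{\dR}(T_l^k)=\HH^k(Y,\cN[s]/s^l).
\end{equation}

It remains to remove the truncation in $s$. Choose $l>n$ such that $s^l$ kills
$\HH^*(Y,\cN[s])$, using Lemma \ref{nilpotent}. For $r\ge0$ we have
$F^r\cN[s]=F^r(\cN[s]/s^l)$. Its cohomology injects into \eqref{DdR}, and the
injection factors through $\HH^k(Y,\cN[s])$. This gives the first assertion of Lemma
\ref{comparison} for $r\ge0$. For $r\le0$ it follows from Lemma \ref{graded}. We also
see that $\HH^k(Y,\cN[s])$ is a subspace of \eqref{DdR} with the induced filtration.

In the exact sequence
\[
0\to\HH^k(Y,\cN[s])\to\HH^k(Y,\cN[s]/s^l)\to\HH^{k+1}(Y,\cN[s])\to0,
\]
the projection from level $2l$ to level $l$ is the identity on the left and is
$s^l=0$ on the right. So $\HH^k(Y,\cN[s])$ is the image of this projection. We define
$T_Y^k$ as the image of $T_{2l}^k\to T_l^k$. On de Rham representations $D_{\dR}$ is
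exact and sends morphisms to strict maps \cite{Fo}. Hence
$D_{\dR}(T_Y^k)=\HH^k(Y,\cN[s])$. Finally, multiplication
$\mathbb U_l(1)\to\mathbb U_l$ induces a morphism $T_Y^k(1)\to T_Y^k$, and it
corresponds to $s$ by {\bf B)} 3. Lemma \ref{comparison} is proved. \qed

\section{Step 4: From the graded pieces to the Brieskorn lattice}

\noindent
{\bf A) Freeness and comparison.}

For $\beta<\gamma$, write $\cG^{[\beta,\gamma)}:=V^\beta\cG/V^\gamma\cG$, and
similarly for $\cL$. By Lemma \ref{nilpotent}, $\HH^*(Y,\cG^{[\beta,\gamma)})$ has
finite dimension, and the eigenvalues of $\vartheta$ on it lie in $[\beta,\gamma)$.
The connecting maps of
\begin{equation}\label{ses}
0\to\cG^{[\beta',\gamma)}\to\cG^{[\beta,\gamma)}\to\cG^{[\beta,\beta')}\to0
\end{equation}
commute with $\vartheta$. Their sources and targets have no eigenvalue in common,
so they vanish.

\begin{lem}\label{inject}
The maps $\HH^*(Y,\cL^{[\beta,\gamma)})\to\HH^*(Y,\cG^{[\beta,\gamma)})$ are
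injective. The connecting maps of the sequences \eqref{ses} for $\cL$ vanish.
\end{lem}

\begin{proof}
If $\beta=\alpha-r$, then $u^r$ identifies $\gr_V^\beta\cL\subset\gr_V^\beta\cG$ with
$F^r\gr_V^\alpha\cG\subset\gr_V^\alpha\cG$. So Lemmas \ref{graded} and
\ref{comparison} give injectivity for $\gamma=\beta+1/M$.

We use induction on $\gamma-\beta$. A connecting map for $\cL$, followed by the
injection for $[\beta',\gamma)$, factors through a connecting map for $\cG$. Hence it
is zero. We thus have a map of short exact sequences of cohomology groups. It is
injective on the two outer terms, and so also on the middle term.
\end{proof}

Put
\[
G^k:=\varinjlim_{\beta\to-\infty}\ \varprojlim_{\gamma\to\infty}
\HH^k(Y,\cG^{[\beta,\gamma)}),\qquad
H^k:=\varprojlim_{\gamma\to\infty}\HH^k(Y,\cL/V^\gamma\cL).
\]
Decomposition into generalized eigenspaces of $\vartheta$ gives
\begin{equation}\label{GM}
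G^k=\bigoplus_\alpha\HH^k(Y,\gr_V^\alpha\cG)((u)).
\end{equation}
By Lemma \ref{inject}, $H^k$ is a $K[[u]]$-submodule of $V^{-n}G^k$, and
\begin{equation}\label{grH}
\gr_V^\gamma H^k=\HH^k(Y,\gr_V^\gamma\cL).
\end{equation}
By Lemma \ref{cofinal} i), it contains $V^0G^k$. Therefore $H^k$ is free of finite
rank, and $H^k[u^{-1}]=G^k$.

Consider the exact sequences
\[
0\to\cL/V^\gamma\cL\xrightarrow{\ u^m\ }\cL/V^{\gamma+m}\cL
\to\cL/(u^m\cL+V^{\gamma+m}\cL)\to0\qquad(\gamma\ge0).
\]
The last term is quasi-isomorphic to $\cL/u^m\cL$ by Lemma \ref{cofinal} ii). All
cohomology groups have finite dimension, so the long exact sequences stay exact in
the limit over $\gamma$. As $u^m$ is injective on $H^{k+1}$, we obtain
\[
H^k/u^mH^k=\HH^k(Y,\cL/u^m\cL).
\]
Lemma \ref{model} now gives $H^{k+1}=u^{-1}\cH^k$, together with assertion 1.

By \eqref{GM} and Lemma \ref{graded}, we have the decomposition in assertion 2, with
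$G^{k,\alpha}=\HH^{k+1}(Y,\cN_\alpha[s])$ and $N=s$. By \eqref{grH},
\[
F^rG^{k,\alpha}=\gr_V^\alpha(u^{r+1}H^{k+1})=\HH^{k+1}(Y,F^{r+1}\cN_\alpha[s]).
\]
So assertion 2 follows from Lemma \ref{comparison}, with $T^k:=T_Y^{k+1}(1)$.

\medskip
\noindent
{\bf B) The Birkhoff problem.}

We drop the index $k$, and put $G:=\cH[u^{-1}]$. Every power $N^j$ comes from a
morphism $T(j)\to T$ of de Rham representations. It is therefore strict:
\[
N^jG^\alpha\cap F^{r-j}G^\alpha=N^jF^rG^\alpha .
\]
Choose a homogeneous Jordan basis for $N$ on $\gr_FG^\alpha$. Lift a generator of
degree $r$ of a block of length $j$ to $v\in F^r$. Then $N^jv\in F^{r-j+1}$. By
strictness we can change $v$ by an element of $F^{r+1}$ so that $N^jv=0$. The vectors
$N^iv$ $(0\le i<j)$ obtained from all blocks form a basis. It defines a splitting
$G^\alpha=\bigoplus_rG^\alpha_r$ of $F$ with $NG^\alpha_r\subset G^\alpha_{r-1}$. Put
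\[
U:=\bigoplus_{\alpha,r}\ \bigoplus_{j\le-r}u^jG^\alpha_r\ \subset\ G .
\]
By the definition of $F$, the space $\gr_V\cH$ is the sum of the $u^jG_r^\alpha$ with
$j\ge-r$. Also $\cH$ contains $V^\gamma G$ for large $\gamma$. Comparing leading terms,
we get $G=\cH\oplus u^{-1}U$. Hence $B:=\cH\cap U$ maps isomorphically onto both
$\cH/u\cH$ and $U/u^{-1}U$. In particular, a $K$-basis of $B$ is a $K[[u]]$-basis of
$\cH$.

For $v\in G_r^\alpha$ we have $\vartheta(u^jv)=(\alpha+j)u^jv-u^jNv$. If $j\le-r$, the
last term lies in $u^{-1}U$. So $\vartheta$ preserves $U$, and it acts diagonally on
$U/u^{-1}U$, by $\alpha-r$ on $u^{-r}G_r^\alpha$. Since $u\vartheta\cH\subset\cH$,
\[
\vartheta B\ \subset\ u^{-1}\cH\cap U\ =\ u^{-1}B\oplus B .
\]
This is assertion 3, and the Main Theorem is proved. \qed

\medskip
\noindent
{\bf C) Proof of the Corollary.}

We use a length argument in the manner of Deligne \cite{De}. We may assume that $S$
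is affinoid with algebra $A$, and that $\mathcal Z$ is quasi-compact. By
\eqref{koszul} and \cite{Ki}, the direct images are coherent. They are computed by the
\v Cech complex of a finite affinoid covering. This is a bounded complex of flat
$A[u]/u^m$-modules with finitely generated cohomology, so it is perfect.

It suffices to show that its minimal model at each maximal ideal $(\mathfrak m,u)$ has
zero differential. By Krull's theorem, this can be checked modulo the powers of
$\mathfrak m$. So we may take $A$ Artinian local, and replace $K$ by its residue
field. Then $\mathcal Z=Z'\times S$ and $\Phi=f+\phi$, where $f$ is a function on
$Z'$ with proper critical set and $\phi$ is nilpotent.

Put $b_k:=\dim\HH^k(Z',\cL_f/u\cL_f)$. The $u$-adically completed \v Cech complex of
$\cL_\Phi$ has a minimal model $Q$ over $A[[u]]$, with $Q^k$ free of rank $b_k$. The
function $e^{\phi/u}$ is a polynomial in $u^{-1}$. After inverting $u$,
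multiplication by it identifies this \v Cech complex with that of $\cL_f\otimes A$.
By the Main Theorem,
\[
\dim_{K((u))}H^k(Q[u^{-1}])=b_k\dim_KA=\dim_{K((u))}Q^k[u^{-1}]
\]
for every $k$. Thus the differential of $Q[u^{-1}]$ is zero. Hence so are those of
$Q$ and of $Q/u^mQ$, as required. \qed

\end{document}
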